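\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{On the uniform rectifiability of spaces\\ with the measure contraction property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\paragraph*{Abstract}
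Non-collapsed spaces with the measure contraction property $\MCP(K,N)$ were recently shown to be rectifiable, but uniform rectifiability was known only under the Riemannian condition $\RCD(K,N)$. We prove that in every $\MCP(K,N)$ space the balls which are far from all $N$-dimensional normed balls satisfy a Carleson packing bound. It follows that compact non-collapsed $\MCP(K,N)$ and $\CD(K,N)$ spaces are uniformly rectifiable. It also follows that, if $N$ is not an integer, every $\MCP(K,N)$ space has Hausdorff dimension at most $N-\eta(N)$, with $\eta(N)>0$.

\section{Introduction}

A metric space $(X,d)$ is \textbf{Ahlfors $N$-regular} if $\Haus^N(B(x,r))$ is comparable to $r^N$, uniformly in $x\in X$ and $0<r<\diam X$. Here $\Haus^N$ is the Hausdorff measure built from the sums $\sum(\diam S_i)^N$. Such a space is \textbf{uniformly rectifiable} if $N$ is an integer and there are $c,\Lambda>0$ with the following property: each of these balls contains a set of measure at least $cr^N$ which is a $\Lambda$-Lipschitz image of a subset of a ball of radius $r$ in $\R^N$. The notion is due to G.~David and S.~Semmes \cite{DS}, and its metric theory was developed by D.~Bate, M.~Hyde and R.~Schul \cite{BHS}.

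A central problem about synthetic Ricci bounds is how much rectifiability they force. In decreasing order of strength, the usual conditions are $\RCD(K,N)$, the curvature-dimension condition $\CD(K,N)$, and the measure contraction property $\MCP(K,N)$ of S.~Ohta \cite{Ohta}, see also \cite{Sturm}. For the first one the picture is clear. $\RCD(K,N)$ spaces are rectifiable \cite{MN}, they are uniformly rectifiable when Ahlfors regular \cite{HVV}, and their Hausdorff dimension is at most $\lfloor N\rfloor$, see \cite{DPG}. All this rests on the splitting theorem, which fails under the other two conditions.

Without it, M.~Magnabosco, A.~Mondino and T.~Rossi \cite{MMR} proved that non-collapsed $\MCP(K,N)$ spaces with unique tangents are rectifiable. The assumption on the tangents has since been removed \cite{Li}:

\begin{theorem}[S.~Li, 2026]\label{thm:Li}
An $\MCP(K,N)$ space $(X,d,\m)$ in which $\m$ has finite upper $N$-density is $N$-rectifiable.
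\end{theorem}

This is an infinitesimal statement, and it leaves two questions open. Are non-collapsed $\MCP(K,N)$ spaces, or even non-collapsed $\CD(K,N)$ spaces, uniformly rectifiable? And if nothing is assumed about the density, can the Hausdorff dimension reach, or approach, a non-integer $N$? We settle both questions by means of a single estimate.

If $N$ is an integer, set
\[
\xi(x,r):=r^{-1}\inf_V d_{GH}\big(\overline B(x,r),\overline B_V(0,r)\big),
\]
where $V$ ranges over the $N$-dimensional normed spaces and $d_{GH}$ is the Gromov--Hausdorff distance. If $N$ is not an integer, set $\xi\equiv1$.

\begin{theorem}\label{thm:main}
For $1<N<\infty$ and $0<\varepsilon<1$ there is $C=C(N,\varepsilon)$ with the following property. Let $(X,d,\m)$ be an $\MCP(K,N)$ space, let $x_0\in X$ and let $R>0$ satisfy $KR^2\ge-1$. Let $n_j$ be the least number of balls of radius $2^{-j}R$ needed to cover
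\[
\{x\in B(x_0,R):\ \xi(x,2^{-j}R)>\varepsilon\}.
\]
Then
\[
\sum_{j=0}^\infty n_j\,2^{-jN}\le C.
\]
\end{theorem}

The Bishop--Gromov inequality bounds each term of the series, so the content of the theorem is summability. Geodesics may branch, the space may be collapsed, and no lower bound on its volume is needed.

\begin{corollary}\label{cor:UR}
Let $(X,d,\m)$ be an $\MCP(K,N)$ space, and suppose that $X$ is compact or that $K\ge0$. If $(X,d)$ is Ahlfors $N$-regular, then it is uniformly rectifiable. In particular, every compact $\MCP(K,N)$ or $\CD(K,N)$ space with $\m=\Haus^N$ is uniformly rectifiable.
\end{corollary}

\begin{corollary}\label{cor:gap}
For $1<N<\infty$ and $0<\varepsilon<1$ there is $\eta(N,\varepsilon)>0$ such that, in every $\MCP(K,N)$ space,
\[
\dim_H\{x:\ \liminf_{r\to0}\xi(x,r)>\varepsilon\}\le N-\eta(N,\varepsilon).
\]
In particular, if $N$ is not an integer then $\dim_HX\le N-\eta(N,1/2)$.
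\end{corollary}

One step of the proof resembles an idea of A.~Julia and A.~Merlo \cite{JM}. They observed that on a set with unit Hausdorff density, balls almost attain a mass bound which is valid for \emph{arbitrary} sets. Comparing a ball with a well chosen competitor then produces a region with almost no mass. Since each good point carries a ball of definite mass, no such point lies deep in that region. This forces a $1$-Lipschitz map, in their case the projection of a homogeneous group on its first layer, to be almost isometric.

Here the inequality valid for arbitrary sets is the measure contraction property. Balls almost attain it when the density ratio is almost the same at two radii. The competitor is a ball from which the shadow of a smaller ball has been removed. We conclude that the distance functions from far away points embed small balls almost isometrically, however far apart the two radii are.

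There is no first layer to serve as a target, so we must also show that these functions span a space of dimension at most $N$. For this we prove that a Lipschitz function can only rarely oscillate on a ball while being almost constant on a smaller ball inside it. We apply this to linear combinations of randomly chosen distance functions, and only then pass to a limit and use Cheeger's differentiation theorem.

\medskip

Several ingredients have precedents. That non-collapsing makes geodesics almost extendable is used by T.~Fujioka and K.~Tashiro \cite{FT}, a related argument for Carnot groups is in \cite{MMR}, and differentiability spaces also appear in \cite{Li}. Counting scales with a monotone density is the method of \cite{CheegerQ,CN}. J.~Azzam \cite{Azzam} deduced uniform rectifiability from a Poincar\'e inequality for sets which already lie in a Euclidean space. Our final embedding in the dual of a space of functions resembles that of \cite{HL}.

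\medskip

Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:shadow} contains the comparison argument and Section \ref{sec:drop} the estimate on Lipschitz functions. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}. Section \ref{sec:discussion} examines what can and cannot be improved.

\section{Preliminaries}\label{sec:prelim}

Throughout, $1<N<\infty$, the space $(X,d)$ is complete, separable and geodesic, and $\m$ is a Borel measure which is positive and finite on balls. Balls $B(x,r)$ are open. Geodesics are minimizing and have constant speed on $[0,1]$. Since $\MCP(K,N)$ implies $\MCP(K',N)$ for $K'\le K$, see \cite{Ohta}, we always assume $K\le0$. We write
\[
\kappa:=\sqrt{-K/(N-1)},\qquad k:=(N-1)\kappa.
\]

\begin{definition}[Measure contraction property]
The space $(X,d,\m)$ satisfies $\MCP(K,N)$ if for every $x\in X$ and every Borel set $A$ with $0<\m(A)<\infty$ there is a probability measure $\Pi$ on the geodesics starting at $x$ such that $\gamma_1$ has law $\m(A)^{-1}\m\llcorner A$ and
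\[
\int_{\{\gamma_t\in G\}}t\Big(\frac{\sinh(t\kappa\ell(\gamma))}{\sinh(\kappa\ell(\gamma))}\Big)^{N-1}d\Pi(\gamma)\le\frac{\m(G)}{\m(A)}
\]
for all $t\in[0,1]$ and all Borel sets $G$. Here $\ell(\gamma)$ is the length of $\gamma$, and the quotient is read as $t$ when $\kappa\ell(\gamma)=0$.
\end{definition}

The function $e^{-s}s^{-1}\sinh s$ is decreasing. Hence, when $A\subset B(x,R)$,
\begin{equation}\label{eq:mcp}
\Pi(\gamma_t\in G)\le t^{-N}e^{k(1-t)R}\,\frac{\m(G)}{\m(A)}\qquad\text{for }0<t\le1.
\end{equation}

\begin{definition}[Density ratio]
For $x\in X$ and $r>0$ let $\vartheta(x,r):=e^{-kr}r^{-N}\m(B(x,r))$.
\end{definition}

Taking $A=B(x,R)$ and $G=B(x,tR)$ in \eqref{eq:mcp} shows that $\vartheta(x,\cdot)$ is non-increasing. It follows that spheres are $\m$-null, that $X$ is proper and that $\dim_HX\le N$. If $K\ge-1$, then $\m$ is doubling at radii up to $10$ with a constant depending only on $N$. The inclusion $B(y,r)\subset B(x,r+d(x,y))$ gives
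\begin{equation}\label{eq:base}
\vartheta(y,r)\le\Big(1+\frac{d(x,y)}r\Big)^Ne^{k\,d(x,y)}\,\vartheta(x,r).
\end{equation}
The space $(X,d/R,\m/R^N)$ satisfies $\MCP(KR^2,N)$, and its density ratio at $(x,s)$ is $\vartheta(x,sR)$. Multiplying $\m$ by a constant preserves $\MCP(K,N)$.

As $X$ is geodesic, the Hausdorff distance between $\overline B(x,r)$ and $\overline B(x',r')$ is at most $d(x,x')+|r-r'|$. Therefore
\begin{equation}\label{eq:xi}
|r\xi(x,r)-r'\xi(x',r')|\le d(x,x')+2|r-r'|.
\end{equation}
For the same reason, if $f$ is Lipschitz then $\osc(f,B(x,r)):=\sup_{B(x,r)}f-\inf_{B(x,r)}f$ is continuous in $(x,r)$. We measure subsets of $X\times(0,\infty)$ with
\[
d\cc(x,r):=d\m(x)\,\frac{dr}r.
\]

The next statement is the compactness and stability of the measure contraction property, see \cite{Ohta}, and \cite{GMS} for the realization in a common space.

\begin{proposition}\label{prop:compact}
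Let $(X_j,d_j,\mu_j,x_j)$ be pointed $\MCP(K_j,N)$ spaces, with $K_j\to0$ and with $\mu_j(B(x_j,1))$ bounded away from $0$ and $\infty$. After passing to a subsequence, there are a pointed $\MCP(0,N)$ space $(Y,d_Y,\mu,x_\infty)$ and isometric embeddings of $Y$ and of all the $X_j$ in a metric space $Z$ such that $x_j\to x_\infty$, $X_j\to Y$ locally in the Hausdorff sense, and $\mu_j\to\mu$ weakly on bounded sets.
\end{proposition}

In this situation let $y_j\in X_j$ converge to $y\in Y$, and let $s>0$. Since the spaces are geodesic, $\overline B_{X_j}(y_j,s)\to\overline B_Y(y,s)$ in the Hausdorff distance. Since spheres are $\mu$-null, $\mu_j(B(y_j,s))\to\mu(B(y,s))$.

Differentiability theory enters only through the following fact.

\begin{proposition}\label{prop:critical}
Let $(Y,d,\mu)$ be an $\MCP(0,N)$ space and let $u_1,\dots,u_M$ be Lipschitz functions on $Y$, with $M>N$. Then there are $y\in Y$ and $\alpha\in\R^M\setminus\{0\}$ such that
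\[
\osc\Big(\sum_i\alpha_iu_i,\,B(y,s)\Big)=o(s)\qquad\text{as }s\to0.
\]
\end{proposition}

\begin{proof}
The measure $\mu$ is doubling, and $Y$ supports a $(1,p)$-Poincar\'e inequality for $p>N$, compare \cite{EB}. Indeed, let $g$ be an upper gradient of $f$ and let $B=B(x,r)$. H\"older's inequality and \eqref{eq:mcp} with $A=B$ give
\[
\fint_B|f-f(x)|\,d\mu\le r\int_0^1\!\!\int g(\gamma_t)\,d\Pi\,dt\le r\Big(\int_0^1t^{-N/p}dt\Big)\Big(\fint_Bg^p\,d\mu\Big)^{1/p}.
\]
Cheeger's theorem \cite{Cheeger} then provides a chart. This is a Borel set $U$ with $\mu(U)>0$ and a Lipschitz map $\varphi:Y\to\R^n$ such that, for every Lipschitz $f$ and $\mu$-almost every $y\in U$, there is a unique $Df(y)\in\R^n$ with
\[
f(z)=f(y)+Df(y)\cdot(\varphi(z)-\varphi(y))+o(d(y,z)).
\]
By \cite{DMR}, $\varphi_\#(\mu\llcorner U)$ is absolutely continuous with respect to the Lebesgue measure of $\R^n$. Hence $n\le\dim_HY\le N<M$. At a point $y\in U$ where all the $u_i$ are differentiable, the vectors $Du_i(y)$ are therefore linearly dependent.
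\end{proof}

For Corollary \ref{cor:UR} we also need one implication of the main result of \cite{BHS}.

\begin{theorem}[Bate--Hyde--Schul]\label{thm:BHS}
Let $N$ be an integer and let $X$ be Ahlfors $N$-regular. Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{eq:bwgl}
\int_0^R\Haus^N\big(\{x\in B(x_0,R):\xi(x,r)>\varepsilon\}\big)\frac{dr}r\le C_\varepsilon R^N
\end{equation}
for all $x_0\in X$ and $0<R<\diam X$. Then $X$ is uniformly rectifiable.
\end{theorem}

\section{Comparison of a ball with the complement of a shadow}\label{sec:shadow}

The next lemma is our counterpart of the comparison argument of \cite{JM}.

\begin{lemma}\label{lem:shadow}
Let $X$ be an $\MCP(K,N)$ space, let $0<s<R$, and suppose that $B(z,\rho)\subset B(y,s)$. Then the set
\[
S:=\{o\in B(y,R):\ d(o,y)-d(o,z)\ge d(y,z)-2\rho\}
\]
satisfies
\[
\frac{\m(S)}{\m(B(y,R))}\ \ge\ 1-\frac{\vartheta(y,s)}{\vartheta(y,R)}\Big(1-\frac{\m(B(z,\rho))}{\m(B(y,s))}\Big).
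\]
\end{lemma}

\begin{proof}
Let $A:=B(y,R)\setminus S$. We may assume that $\m(A)>0$. If a geodesic from $y$ to a point $o$ passes through some $w\in B(z,\rho)$, then
\[
d(o,y)-d(o,z)\ge d(o,y)-d(o,w)-\rho=d(y,w)-\rho\ge d(y,z)-2\rho.
\]
So geodesics from $y$ to $A$ miss $B(z,\rho)$, and at time $t=s/R$ they all lie in $G:=B(y,s)\setminus B(z,\rho)$. By \eqref{eq:mcp},
\[
\m(A)\le(R/s)^Ne^{k(R-s)}\big(\m(B(y,s))-\m(B(z,\rho))\big).
\]
It remains to divide by $\m(B(y,R))$.
\end{proof}

Thus, if $\vartheta(y,s)/\vartheta(y,R)$ is close enough to $1$ in terms of $\rho/s$, a definite proportion of the functions $d(o,\cdot)$ almost realize the distance from $y$ to $z$. The bound does not deteriorate as $s/R\to0$. This will allow one family of functions to serve arbitrarily many scales.

\section{Loss of oscillation for Lipschitz functions}\label{sec:drop}

\begin{definition}
Let $f:X\to\R$ be $1$-Lipschitz, let $0<a\le1$ and let $L\ge1$. We denote by $D(f,a,L)$ the open set of those $(x,r)\in X\times(0,\infty)$ for which
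\[
\osc(f,B(x,r))>ar\qquad\text{and}\qquad\osc(f,B(y,r/L))<\frac a{24}\cdot\frac rL\quad\text{for some }y\in B(x,r).
\]
\end{definition}

It will be essential that the factor $1/24$ does not depend on $L$.

\begin{proposition}\label{prop:drop}
Let $X$ be an $\MCP(K,N)$ space with $K\ge-1$, and let $B_0=B(x_0,1)$. Then
\[
\cc\big(D(f,a,L)\cap(B_0\times(0,1))\big)\le C(N,a,L)\,\m(B_0).
\]
\end{proposition}

\begin{proof}
Put $b:=a/24$, $\sigma:=1/(16L)$ and $D_r:=\{x\in B_0:(x,r)\in D(f,a,L)\}$. We have
\[
\int_0^1\m(D_r)\frac{dr}r=\int_\sigma^1\sum_{l\ge0}\m(D_{\tau\sigma^l})\frac{d\tau}\tau.
\]
It is therefore enough to bound the partial sums of the series, uniformly in $\tau\in(\sigma,1)$.

Fix $\tau$ and finitely many radii $r=\tau\sigma^l$. For each of them choose a maximal $4r$-separated subset of $D_r$. This gives a finite family of pairs $(x_i,r_i)$. Among the balls $B_i:=B(x_i,2r_i)$, those of equal radius are disjoint. By doubling, it suffices to prove that
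\begin{equation}\label{eq:sumB}
\sum_i\m(B_i)\le C(N,a,L)\,\m(B_0).
\end{equation}
Let $s_i:=r_i/L$, and choose $y_i\in B(x_i,r_i)$ with $\osc(f,B(y_i,s_i))<bs_i$. In Steps 1 and 2 we fix $i$ and write
\[
J:=\{j:r_j<r_i\},\qquad F:=\bigcup_{j\in J}\overline B(y_j,s_j/2),\qquad G:=B_i\setminus F.
\]

\emph{Step 1: $\m(G)\ge c\,\m(B_i)$, with $c=c(N,a)>0$.}
Let $A:=B(x_i,r_i)$. There are two points of $A$ at which the values of $f$ differ by more than $ar_i$. One of them, call it $z$, satisfies
\[
\fint_A|f-f(z)|\,d\m>ar_i/2.
\]
Let $\Pi$ be given by the measure contraction property for $z$ and $A\subset B(z,2r_i)$.

A geodesic $\gamma$ from $z$ to a point of $A$ has length $\ell<2r_i$. Each of its points is within $\ell/2$ of an endpoint, so $\gamma$ stays in $B_i$. Let $\tilde\gamma:[0,\ell]\to X$ be its parametrization by arc length. If $j\in J$ and $\tilde\gamma(u)\in\overline B(y_j,s_j/2)$, then $f\circ\tilde\gamma$ oscillates by less than $bs_j$ on the part of $[0,\ell]$ contained in $(u-s_j/2,u+s_j/2)$.

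These open intervals cover the compact set $\tilde\gamma^{-1}(F)$. Extract a finite subcover in which no real number belongs to more than two intervals. Its total length is at most $2(\ell+r_i)\le6r_i$. Hence the image of $\tilde\gamma^{-1}(F)$ under $f\circ\tilde\gamma$ has Lebesgue measure at most $6br_i=ar_i/4$. Since $f\circ\tilde\gamma$ is $1$-Lipschitz and its image is an interval,
\[
|f(\gamma_1)-f(z)|\le\frac{ar_i}4+2r_i\,\big|\{t\in[0,1]:\gamma_t\in G\}\big|.
\]
Integrate with respect to $\Pi$, and use \eqref{eq:mcp} for $t\ge a/16$. This yields
\[
\frac a8<\int_0^1\Pi(\gamma_t\in G)\,dt\le\frac a{16}+\Big(\frac{16}a\Big)^Ne^{2k}\,\frac{\m(G)}{\m(A)},
\]
and Step 1 follows by doubling.

\medskip

\emph{Step 2: many points of $G$ lie in few smaller balls.}
Let $J':=\{j\in J:B_j\cap G\ne\emptyset\}$. We claim that the balls $B(y_j,s_j/4)\subset B_j$, with $j\in J'$, are pairwise disjoint. For equal radii this is clear. Suppose that $j,j'\in J'$, that $r_{j'}<r_j$, and that the two balls meet. As $\diam B_{j'}\le4\sigma r_j=s_j/4$, we get $B_{j'}\subset\overline B(y_j,s_j/2)\subset F$. This contradicts $j'\in J'$, and the claim is proved.

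All these balls lie in $B(x_i,3r_i)$, so doubling gives
\[
\sum_{j\in J'}\m(B_j)\le C(N,L)\,\m(B_i).
\]
By Chebyshev's inequality and Step 1, there is an integer $h=h(N,a,L)$ such that
\[
G_i:=\{w\in G:\ w\in B_j\text{ for at most }h\text{ indices }j\in J\}
\]
has measure at least $\frac c2\m(B_i)$.

\medskip

\emph{Step 3: summation.}
No point $w$ belongs to more than $h+1$ of the sets $G_i$. Indeed, among the indices with $w\in G_i$, choose one for which $r_i$ is largest. Any other index $j$ with $w\in G_j$ has $r_j<r_i$ and $w\in B_j$, and there are at most $h$ of those. Thus
\[
\frac c2\sum_i\m(B_i)\le\sum_i\m(G_i)\le(h+1)\,\m(B(x_0,3)),
\]
which proves \eqref{eq:sumB}.
\end{proof}

\section{Non-flat balls in spaces with the measure contraction property}\label{sec:proof}

We first treat the scales at which the density ratio has hardly changed.

\begin{proposition}\label{prop:pinched}
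For $0<\varepsilon<1$ there are $\delta>0$ and $C_1$, depending only on $N$ and $\varepsilon$, with the following property. If $X$ is an $\MCP(K,N)$ space, $x_0\in X$ and $KR^2\ge-1$, then
\[
P(x_0,R):=\{(x,r)\in B(x_0,R)\times(0,R):\ \vartheta(x,r)\le(1+\delta)\vartheta(x,R),\ \ \xi(x,r)>\varepsilon\}
\]
satisfies $\cc(P(x_0,R))\le C_1\,\m(B(x_0,R))$.
\end{proposition}

\begin{proof}
By scaling, we consider only spaces with $R=1$, $K\ge-1$ and $\m(B_0)=1$, where $B_0=B(x_0,1)$. For $x\in B(x_0,2)$, the number $\vartheta(x,1)$ then lies between two positive constants depending only on $N$.

\medskip

\emph{Step 1: countably many error functions.}
For each integer $n\ge2$ define
\[
\beta_n(x,r):=\mathbf 1_{\{nr\le1\}}\fint_{B(x,nr)}\Big(\frac1{\vartheta(y,nr)}-\frac1{\vartheta(y,r/n)}\Big)d\m(y)\ \ge0.
\]
A non-negative non-decreasing function $g$ satisfies $\int_0^{1/n}(g(nr)-g(r/n))\frac{dr}r\le2g(1)\log n$. Apply this to $g=1/\vartheta(y,\cdot)$. By Fubini's theorem and doubling,
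\[
\int_{B_0\times(0,1)}\beta_n\,d\cc\le C(N)\log n\int_{B(x_0,2)}\frac{d\m(y)}{\vartheta(y,1)}\le C(N,n).
\]

Next let $M:=\lfloor N\rfloor+1$, and let $\pp$ be the restriction of $\m$ to $B(x_0,3)$, normalized to have mass one. Consider the indices $\omega=(\alpha,n,q,L)$, where $\alpha\in\mathbb Q^M$ has $\sum|\alpha_i|\le1$ and $n,q,L$ are positive integers. Define
\[
\beta_\omega(x,r):=\pp^{\otimes M}\Big(\Big\{(o_1,\dots,o_M):\ (x,nr)\in D\Big(\sum_i\alpha_i\,d(o_i,\cdot),\,\frac1q,\,L\Big)\Big\}\Big).
\]
The condition in braces is open in $(x,r,o_1,\dots,o_M)$. Fubini's theorem and Proposition \ref{prop:drop} give
\[
\int_{B_0\times(0,1)}\beta_\omega\,d\cc\le C(N,1/q,L)+\log n.
\]
List the functions of both kinds as $\beta^1,\beta^2,\dots$, in an order which does not depend on $X$. Let $\Gamma_1,\Gamma_2,\dots$ be the bounds just obtained for their integrals. These do not depend on $X$ either.

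\medskip

\emph{Step 2: passing to a limit.}
Suppose that the proposition is false. For each $j$ there is then a normalized space $X_j$ in which the set $P(x_0,1)$, defined with $\delta=1/j$, has $\cc$-measure greater than $\log j+j(\Gamma_1+\dots+\Gamma_j)$. By Chebyshev's inequality this set contains a pair $(x_j,r_j)$ with $r_j<1/j$ and $\beta^i(x_j,r_j)\le1/j$ for all $i\le j$. Thus
\begin{equation}\label{eq:betazero}
\beta^i(x_j,r_j)\to0\ \text{ for every }i,\qquad\text{while}\qquad\xi(x_j,r_j)>\varepsilon.
\end{equation}
We omit the index $j$ from the objects $d,\m,\vartheta,\pp,x_0$ attached to $X_j$. Along a subsequence, $\vartheta(x_j,r_j)$ and $\vartheta(x_j,1)$ converge to a common limit $\theta\in(0,\infty)$.

Apply Proposition \ref{prop:compact} to the spaces $(X_j,d/r_j,\m/r_j^N,x_j)$. We obtain an $\MCP(0,N)$ space $(Y,d_Y,\mu,x_\infty)$ and an ambient space $(Z,d_Z)$. Whenever $y_j\in X_j$ converges to $y\in Y$ and $s>0$,
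\begin{equation}\label{eq:thetaconv}
\vartheta(y_j,sr_j)\to\vartheta_Y(y,s)=s^{-N}\mu(B(y,s)).
\end{equation}

\medskip

\emph{Step 3: the limit satisfies}
\begin{equation}\label{eq:uniform}
\mu(B(y,s))=\theta s^N\qquad\text{for all }y\in Y\text{ and }s>0.
\end{equation}
Let $y\in Y$, let $n>d_Y(y,x_\infty)$ with $n\ge2$, and choose $y_j\to y$. Suppose that $\vartheta_Y(y,1/n)>\vartheta_Y(y,n)$. By \eqref{eq:thetaconv} and \eqref{eq:base} there is $\rho>0$ such that, for large $j$, the integrand in $\beta_n(x_j,r_j)$ exceeds a fixed positive number on $B(y_j,\rho r_j)\subset B(x_j,nr_j)$. By doubling, this contradicts \eqref{eq:betazero}.

Hence $\vartheta_Y(y,s)$ does not depend on $s$. Letting the radius tend to infinity in \eqref{eq:base}, applied in $Y$ with $k=0$, shows that it does not depend on $y$ either. Its value is $\vartheta_Y(x_\infty,1)=\theta$.

\medskip

\emph{Step 4: the limiting distance functions determine the metric.}
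Let $\mathcal L$ be the set of $1$-Lipschitz functions on $Y$ vanishing at $x_\infty$. It is compact and metrizable for locally uniform convergence. To $o\in X_j$ associate
\[
u_o:=\big(d_Z(o,\cdot)-d_Z(o,x_\infty)\big)\big|_Y\in\mathcal L.
\]
The map $o\mapsto u_o$ is continuous. Let $\nu_j$ be the image of $\pp$ under it. Along a subsequence, $\nu_j$ converges weakly to a probability measure $\nu$ on $\mathcal L$. Let $\mathcal F$ be the support of $\nu$. We claim that
\begin{equation}\label{eq:norming}
d_Y(y,z)=\sup_{u\in\mathcal F}|u(y)-u(z)|\qquad\text{for all }y,z\in Y.
\end{equation}

Fix $y\ne z$, put $s:=2d_Y(y,z)$, and let $0<\rho<d_Y(y,z)/2$. Choose $y_j\to y$ and $z_j\to z$. For large $j$ we have, in the original metric of $X_j$,
\[
B(z_j,\rho r_j)\subset B(y_j,sr_j)\qquad\text{and}\qquad B(y_j,1)\subset B(x_0,3).
\]
Let $S_j$ be the set given by Lemma \ref{lem:shadow} for the first pair of balls and $R=1$.

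By \eqref{eq:thetaconv} and \eqref{eq:uniform}, $\vartheta(y_j,sr_j)\to\theta$, and the ratio of the measures of the two small balls tends to $(\rho/s)^N$. Since $d(y_j,x_j)=O(r_j)\to0$, inequality \eqref{eq:base} gives $\vartheta(y_j,1)\to\theta$ as well. The lemma therefore yields
\[
\liminf_{j\to\infty}\frac{\m(S_j)}{\m(B(y_j,1))}\ge(\rho/s)^N,
\]
and so $\liminf_j\pp(S_j)>0$. For large $j$ and every $o\in S_j$, the function $u_o$ belongs to the closed set
\[
T:=\{u\in\mathcal L:\ u(y)-u(z)\ge d_Y(y,z)-3\rho\}.
\]
Consequently $\nu(T)\ge\limsup_j\nu_j(T)>0$, so $T$ meets $\mathcal F$. Letting $\rho\to0$ proves \eqref{eq:norming}.

\medskip

\emph{Step 5: the linear span $W$ of $\mathcal F$ has dimension at most $N$.}
Otherwise $\mathcal F$ contains linearly independent functions $u_1,\dots,u_M$. Let $y$ and $\alpha$ be given by Proposition \ref{prop:critical}, normalized so that $\sum|\alpha_i|=1/2$. The function $w:=\sum\alpha_iu_i$ vanishes at $x_\infty$ and is not identically zero.

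Choose an integer $n>d_Y(y,x_\infty)$ such that $w$ is not constant on $B(x_\infty,n)$. Then choose an integer $q$, and after it an integer $L$, so large that
\begin{equation}\label{eq:strict}
\osc(w,B(x_\infty,n))>\frac nq\qquad\text{and}\qquad\osc(w,B(y,n/L))<\frac1{24q}\cdot\frac nL.
\end{equation}
Both inequalities are strict. So there are $\alpha'\in\mathbb Q^M$ with $\sum|\alpha'_i|\le1$ and open neighbourhoods $U_i\subset\mathcal L$ of the $u_i$ such that \eqref{eq:strict} holds, with a fixed positive margin, for every function $\sum\alpha'_iv_i$ with $v_i\in U_i$.

Suppose that $o_1,\dots,o_M\in X_j$ satisfy $u_{o_i}\in U_i$. The function $\sum\alpha'_i\,d_Z(o_i,\cdot)$ is $1$-Lipschitz on $Z$, and on $Y$ it differs from $\sum\alpha_i'u_{o_i}$ by a constant. Choose $y_j\to y$. The balls of the rescaled $X_j$ with centres $x_j,y_j$ and radii $n,n/L$ converge in the Hausdorff distance to the two balls in \eqref{eq:strict}. Hence, for all $j$ beyond an index which does not depend on the $o_i$,
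\[
(x_j,nr_j)\in D\Big(\sum_i\alpha'_i\,d(o_i,\cdot),\,\frac1q,\,L\Big).
\]
With $\omega=(\alpha',n,q,L)$ we obtain
\[
\liminf_{j\to\infty}\beta_\omega(x_j,r_j)\ge\liminf_{j\to\infty}\prod_i\nu_j(U_i)\ge\prod_i\nu(U_i)>0,
\]
because each $u_i$ lies in the support of $\nu$. This contradicts \eqref{eq:betazero}.

\medskip

\emph{Step 6: $Y$ is an $N$-dimensional normed space.}
The compact set $\mathcal F$ spans the finite dimensional space $W$. So $\|v\|:=\sup_{u\in\mathcal F}|v(u)|$ is a norm on $V:=W^*$. By \eqref{eq:norming}, sending a point of $Y$ to evaluation at that point is an isometric embedding. We may thus regard $Y$ as a closed subset of $V$.

By \eqref{eq:uniform}, $\dim_HY=N$. Step 5 then forces $\dim V=N$. In particular $N$ is an integer.

Let $\lambda$ be the Haar measure of $V$ which gives mass $\theta$ to the unit ball. By \eqref{eq:uniform}, $\mu$ and $\lambda$ agree on all balls of $V$ centred on $Y$. Hence $\mu(B)\le2^N\lambda(B)$ for every ball $B$ of $V$, so $\mu\ll\lambda$, and Lebesgue's differentiation theorem gives $\mu=\lambda\llcorner Y$. Using \eqref{eq:uniform} once more, $Y$ has full $\lambda$-measure in every ball centred at $x_\infty$. Being closed, $Y$ equals $V$.

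It follows that $\xi(x_j,r_j)\to0$, which contradicts \eqref{eq:betazero}.
\end{proof}

We now sum over the possible values of the density ratio.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By scaling we may assume that $R=1$, $K\ge-1$ and $\m(B(x_0,1))=1$. In this proof constants depend only on $N$ and $\varepsilon$. Set
\[
E:=\{(x,r)\in B(x_0,2)\times(0,1):\ \xi(x,r)>\varepsilon/2\}.
\]
We first show that
\begin{equation}\label{eq:weighted}
\int_E\frac{d\cc}{\vartheta}\le C.
\end{equation}
Let $\delta$ and $C_1$ be given by Proposition \ref{prop:pinched} for $\varepsilon/2$, and put $\tau:=\sqrt{1+\delta}$. Choose $\zeta\in(0,1)$ with $(1+\zeta)^Ne^{\zeta\sqrt{N-1}}\le\tau$. There is $\theta_0=\theta_0(N)>0$ such that $\vartheta\ge\theta_0$ on $E$. For $l\ge0$ let
\[
\theta_l:=\tau^l\theta_0,\qquad E_l:=\{(x,r)\in E:\ \theta_l\le\vartheta(x,r)<\tau\theta_l\}.
\]
Since $\sum_l\theta_l^{-1}\le C$, it suffices to bound $\cc(E_l)$ independently of $l$.

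Fix $l$, and let $A$ be the projection of $E_l$ on $X$. For $x\in A$ let $R(x)$ be the largest $r\in(0,1]$ with $\vartheta(x,r)\ge\theta_l$. The basic covering theorem \cite[2.8.4]{Federer}, applied to the balls $B(x,\zeta R(x)/3)$, gives countably many points $x_i\in A$, with radii $R_i:=R(x_i)$, such that:
\begin{itemize}
\item[(i)] the balls $B(x_i,\zeta R_i/3)$ are pairwise disjoint;
\item[(ii)] for each $x\in A$ there is $i$ with $R(x)\le2R_i$ and $d(x,x_i)<\zeta R_i$.
\end{itemize}
Let $(x,r)\in E_l$ and take $i$ as in (ii). Then $r\le R(x)\le2R_i$, and \eqref{eq:base} gives
\[
\vartheta(x,r)<\tau\theta_l\le\tau\,\vartheta(x_i,R_i)\le\tau^2\,\vartheta(x,R_i)=(1+\delta)\,\vartheta(x,R_i).
\]
So $(x,r)$ lies either in $P(x_i,R_i)$ or in $B(x_i,R_i)\times[R_i,2R_i]$. By Proposition \ref{prop:pinched}, doubling and (i),
\[
\cc(E_l)\le(C_1+\log2)\sum_i\m(B(x_i,R_i))\le C\,\m(B(x_0,3))\le C.
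\]
This proves \eqref{eq:weighted}.

For each $j\ge0$ choose a maximal $2^{-j}$-separated subset of $\{x\in B(x_0,1):\xi(x,2^{-j})>\varepsilon\}$. It has at least $n_j$ elements. To each of its points $z$ associate the box
\[
Q:=B(z,\varepsilon r/4)\times\big((1-\varepsilon/8)r,\,r\big),\qquad r=2^{-j}.
\]
As $j$ and $z$ vary these boxes are pairwise disjoint, and by \eqref{eq:xi} they are contained in $E$. On $Q$ we have $1/\vartheta\ge(r/2)^N/\m(B(z,2r))$. By doubling, $\int_Q\vartheta^{-1}d\cc\ge c\,2^{-jN}$. Summing over all boxes and using \eqref{eq:weighted} completes the proof.
\end{proof}

\section{The dimension gap and the case of Ahlfors regular spaces}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Let $C$ be the constant of Theorem \ref{thm:main}. Fix an integer $J\ge\max\{2C,1\}$ and put $\eta:=1/J$. The set in the statement is contained in a countable union of sets of the form
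\[
S:=\{x:\ \xi(x,r)>\varepsilon\text{ for all }0<r\le R_0\},\qquad KR_0^2\ge-1.
\]
Consider a ball $B(x,R)$ with $R\le R_0$. By Theorem \ref{thm:main}, some $j\in\{1,\dots,J\}$ has $n_j2^{-jN}\le1/2$. So $S\cap B(x,R)$ is covered by $n_j$ balls of radius $2^{-j}R\le R/2$, and
\[
n_j\,(2^{-j}R)^{N-\eta}\le\tfrac12\,2^{j\eta}R^{N-\eta}\le R^{N-\eta}.
\]
Repeat the construction in each of the new balls, and iterate. The radii tend to zero, and the sum of their $(N-\eta)$-th powers never exceeds $R^{N-\eta}$. Hence $\Haus^{N-\eta}(S\cap B(x,R))<\infty$, and $\dim_HS\le N-\eta$. If $N$ is not an integer, then $S=X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:UR}]
Suppose that $X$ is Ahlfors $N$-regular. Then $\dim_HX=N$, so $N$ is an integer by Corollary \ref{cor:gap}. Let $\Lambda$ be such that $\Haus^N(B(x,r))\le\Lambda r^N$ for all $x$ and $r$.

Let $0<\varepsilon<1$ and assume first that $4KR^2\ge-1$. For $R'\in[R,2R]$, Theorem \ref{thm:main} applied to $B(x_0,R')$ gives
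\[
\sum_{j\ge0}\Haus^N\big(\{x\in B(x_0,R):\xi(x,2^{-j}R')>\varepsilon\}\big)\le C\Lambda(2R)^N.
\]
Integrating against $dR'/R'$ yields \eqref{eq:bwgl}. If $K=0$ this covers all radii. If $K<0$ and $X$ is compact, let $R_0:=(4|K|)^{-1/2}$ and cover $X$ by finitely many balls of radius $R_0$. The left-hand side of \eqref{eq:bwgl} is then bounded uniformly for $R_0\le R<\diam X$, so \eqref{eq:bwgl} holds for these radii too. Theorem \ref{thm:BHS} shows that $X$ is uniformly rectifiable.

Finally, let $X$ be compact with $\m=\Haus^N$. The upper density theorem \cite[2.10.19]{Federer} gives $\limsup_{r\to0}(2r)^{-N}\m(B(x,r))\le1$ for almost every $x$. By monotonicity, $\vartheta(x,\cdot)\le2^N$ for a dense set of points $x$, and by \eqref{eq:base} for every $x$. With $\Delta:=2\diam X$, monotonicity also gives
\[
\vartheta(x,r)\ge e^{-k\Delta}\Delta^{-N}\m(X)\qquad\text{for }r\le\Delta.
\]
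So $X$ is Ahlfors $N$-regular. The statement for $\CD(K,N)$ spaces follows because they satisfy $\MCP(K,N)$, see for instance \cite[Section 2]{MMR}.
\end{proof}

\section{Discussion of the results}\label{sec:discussion}

Every $N$-dimensional normed space satisfies $\MCP(0,N)$, so Euclidean balls cannot replace normed balls in the definition of $\xi$. More generally, Theorem \ref{thm:main} applies to complete reversible Finsler manifolds with weighted Ricci curvature $\mathrm{Ric}_N\ge K$, which are $\CD(K,N)$ spaces by \cite{OhtaF}. The constant does not depend on the convexity or the smoothness of their tangent norms.

The regularity exponent in Corollary \ref{cor:UR} has to be the parameter $N$. The sub-Riemannian Heisenberg group satisfies $\MCP(0,5)$, see \cite{Juillet}, and it is Ahlfors $4$-regular and purely $4$-unrectifiable. For the same reason our method, which uses only $\MCP(K,N)$, cannot decide whether collapsed $\CD(K,N)$ spaces are rectifiable. For recent progress on that problem see \cite{MR}.

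The constants in Proposition \ref{prop:pinched} come from compactness, so the gap in Corollary \ref{cor:gap} is not explicit. We do not obtain the bound $\dim_HX\le\lfloor N\rfloor$ which \cite{DPG} gives for $\RCD(K,N)$ spaces. One cannot hope to show that the dimension is always an integer, since this already fails for Ricci limit spaces \cite{PW}.

Finally, the limit space in Section \ref{sec:proof} was identified using more than \eqref{eq:uniform}: Step 5 depends on the choice of the scales $r_j$. We do not know whether every $\MCP(0,N)$ space satisfying \eqref{eq:uniform} is a normed space. Proposition \ref{prop:drop} is what allows the proof to do without such a rigidity theorem.

\end{document}
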